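\documentclass{amsart}
\usepackage{amsthm,amssymb}

\title{Simple Modules and Sections on equivalued affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\widehat{\mathbb{X}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
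\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\begin{abstract}
For $G$ a simple algebraic group in characteristic $p\geq5$, we prove a Borel--Weil theorem for all simple $G$-modules. As a module over a maximal torus, each of them is the space of sections of an explicit Cohen--Macaulay sheaf on an affine Springer fiber, and this sheaf has no higher cohomology. In simply laced type the fiber is that of $ts$, with $s$ regular semisimple. The sheaves are the values of an exact functor on all finite dimensional $G$-modules. We deduce that dimensions of simple modules are degrees of effective cycles, and a version over $\mathbb{C}$ for quantum groups at roots of unity.
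\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simple, simply connected group over an algebraically closed field $k$, of characteristic $p\geq5$ unless we say otherwise. Fix a maximal torus and a Borel subgroup $T\subset B$. As in \cite{J}, the roots of $B$ are the negative ones. We write $R$ for the root system, $\rho$ for the half sum of the positive roots, $W_f$ for the Weyl group, $w_0$ for its longest element, and $N=\dim G/B$. For a weight $\mu$, let $\chi(\mu)$ be the equivariant Euler characteristic of $\cO(\mu)$ on $G/B$, which is given by Weyl's formula. For $\mu$ dominant we have the Weyl, induced, simple and tilting modules $\Delta(\mu)$, $\nabla(\mu)$, $L(\mu)$ and $T(\mu)$.

We use the loop group whose affine Weyl group is the group $W=W_f\ltimes\ZZ R$ of the linkage principle. If $G$ is simply laced, this is $G(k((t)))$. In types $B_n,C_n,F_4,G_2$ we write $G=H^\sigma$, with $H$ of type $D_{n+1},A_{2n-1},E_6,D_4$ and $\sigma$ a pinned automorphism of order $r$. We then take $H(k((t)))^\sigma$, where $\sigma$ also multiplies $t$ by a primitive $r$th root of unity. We refer to \cite{PR} for these groups. The affine simple roots are $\alpha_0=\delta-\vartheta,\alpha_1,\dots,\alpha_n$, where $\vartheta$ is the dominant short root, and the simple reflections are $s_0,\dots,s_n$. Let $\fB$ be the Iwahori subgroup attached to $B$. A proper subset $J\subset\{0,\dots,n\}$ gives a finite group $W_J$, a parahoric $\fP_J$ and a partial affine flag variety $\Fl_J$. We omit $J$ when it is empty. Let ${}^fW$ be the set of $w$ minimal in $W_fw$, and ${}^fW^J$ the set of $w$ minimal in $wW_J$ with $wW_J\subset{}^fW$.

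Adding the central extension and loop rotation gives a Kac--Moody group, with weight lattice $\XX$. A weight $\lambda\in\XX$ has a restriction $\overline\lambda$ to $T$ and a level $\langle\lambda,\alpha_0^\vee+\vartheta^\vee\rangle$. We call $\lambda$ \emph{$J$-dominant} if it is dominant and fixed by $W_J$. It then defines a nef line bundle $\cL_\lambda$ on $\Fl_J$, which is ample when the stabilizer of $\lambda$ is exactly $W_J$. Every dominant weight of $G$ has the form
$$\mu_w=\overline{w\lambda}-\rho,$$
with $\lambda$ dominant of level $p$, $W_J$ its stabilizer and $w\in{}^fW^J$. By the linkage principle, the category of finite dimensional $G$-modules is the direct sum of the Serre subcategories $\Rep_\lambda$ generated by the $L(\mu_w)$, $w\in{}^fW^J$.

The affine Springer fiber we study is the locus $\Fl_{J,\gamma}\subset\Fl_J$ of parahoric subalgebras containing the following element $\gamma$. Here Lie algebras are those of the adjoint groups. In simply laced type $\gamma=ts$, with $s$ a regular element of the Cartan subalgebra. Otherwise we take a $\sigma$-invariant $\gamma=ts+t^rs'$, with $s,s'$ in the Cartan subalgebra of $H$. We require $\beta(s)\neq0$ for the roots $\beta$ of $H$ moved by $\sigma$, and $\beta(s')\neq0$ for the others. In all cases $\gamma$ is equivalued in the following sense: the $\alpha$-weight space of the loop algebra, for $\alpha\in R$, is a line over $k((t))$ or $k((t^r))$, and $\operatorname{ad}\gamma$ acts on it by a uniformizer.

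Line bundles on $G/B$ produce the modules $\nabla(\mu)$, which are rarely simple in characteristic $p$. Our aim is to obtain the simple modules by replacing $G/B$ with $\Fl_{J,\gamma}$. We define a coherent sheaf $\cS_w$ as the image of an explicit map, without using representation theory. We prove that it is Cohen--Macaulay of dimension $N$ and that, as $T$-modules,
$$H^0(\cS_w\otimes\cL_\lambda)\cong L(\mu_w),\qquad H^{>0}(\cS_w\otimes\cL_\lambda)=0.$$
This holds for every simple module of $G$, including singular weights and primes below the Coxeter number. In fact $\cS_w$ is the image of $L(\mu_w)$ under an exact functor, and the same two statements hold for all modules (Theorem \ref{main}).

Over $\mathbb{C}$, Boixeda Alvarez \cite{BA} describes the components $Y_w$ of the fiber of $ts$, and proves in type $A$ that their fixed points form the Bruhat interval below $w_0w$. He gives two motivations: a question of Le Hung on degrees of bundles on the components, and the relation of this space to quantum groups and to representations in characteristic $p$. Our theorem gives such a relation directly. Its corollaries express dimensions of simple modules as sums of degrees of components, and recover the Bruhat interval as the fixed points of the support of $\cS_w$.

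Earlier links between this fiber and representations go through its topology. Its cohomology is related to the center of the small quantum group in \cite{BBASV}. Microsheaves on it, with coefficients of characteristic zero, are related to the principal block of the small quantum group in \cite{BBAMY}, where a version in characteristic $p$ is left open. Feng and Le Hung \cite{FLH} use the resulting map of Grothendieck groups to attach cycles to modular representations. A functor to coherent sheaves refining such cycles is in the spirit of \cite{EGH}. Simple modules also have a coherent description in \cite{BMR}, by complexes of sheaves and for $p$ larger than the Coxeter number.

Our proof has two main external inputs. These are the braid relations of Bezrukavnikov and Riche \cite{BR}, and the description of tilting modules by Riche and Williamson \cite{RW1,RW2}. The correspondences of Section 2 are the affine versions of those in \cite{BR}, and appear in \cite{VV}. The idea of proving vanishing by moving a real twisting parameter across walls comes from the work of Davis and Vilonen \cite{DV} on Hodge modules over $\mathbb{C}$.

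\subsection{Organization of the paper}
Section 2 constructs the sheaves. Section 3 states the theorem, deduces it from the results of the appendices, and gives the consequences for degrees and fixed points. Appendix A proves the vanishing statements. Appendix B constructs the functor, starting from tilting modules.

\section{Sheaves on equivalued affine Springer fibers}

In this section and in Appendix A, the field $k$ may also have characteristic $0$. We first work with all elements of the Iwahori Lie algebra at once, and then specialize to $\gamma$.

Let $\fb=\fh\oplus\fn$ be the Iwahori Lie algebra, extended by loop rotation, and let $\fp_J\supset\fb$ be the parahoric ones. The roots $\alpha_0,\dots,\alpha_n$ are coordinates on $\fh$, and we regard them as invariant functions on $\fb$. From now on $\fB$ and $\fP_J$ are taken inside the Kac--Moody group.

Let $X$ be $\Fl_J$ or a point, and let $\mathsf{D}(X)$ be the bounded derived category of $\fB$-equivariant coherent sheaves on $\fb\times X$. By this we mean that each object is pulled back from the product of a finite dimensional quotient of $\fb$ with a Schubert variety. Dimensions are computed there. All functors are derived, and $D^{\leq0}$ denotes the complexes without cohomology in positive degrees. We write $\theta_\lambda$ for the twist by the character $\lambda$ of $\fB$, and $\DD$ for Grothendieck--Serre duality relative to $\fb$.

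For $0\leq i\leq n$ consider
$$C_i=\{(\xi,g\fB)\in\fb\times\fP_i/\fB\mid g^{-1}\xi\in\fb\}.$$
In suitable coordinates $[u:v]$ on $\fP_i/\fB=\mathbb{P}^1$ its equation is $u(\alpha_iv+e_iu)=0$, where $e_i$ is the coefficient in $\xi$ of the $i$th simple root vector. So $C_i$ is reduced and has two components. The component $C_i^0=\{u=0\}$ is a copy of $\fb$, and the other one, $C_i^1$, is the blow-up of $\fb$ along $\alpha_i=e_i=0$. They meet in the divisor $D_i=\{u=\alpha_i=0\}$.

There are two maps $a,b:[C_i\times X/\fB]\to[\fb\times X/\fB]$, which send $(\xi,g\fB,x)$ to $(\xi,x)$ and to $(g^{-1}\xi,g^{-1}x)$. For $m\in\ZZ$ we define
$$\Xi_iE=a_*b^*E,\qquad \TT_i^{(m)}E=a_*\big(\cO_{C_i^1}(mD_i)\otimes b^*E\big),\qquad \TT_i^+=\TT_i^{(0)},\quad\TT_i^-=\TT_i^{(-1)}.$$
For a word $\bi=(i_1,\dots,i_d)$ we write $\Xi_\bi=\Xi_{i_1}\cdots\Xi_{i_d}$. We define $\TT_w^\pm$ in the same way from a reduced word for $w$; by Lemma \ref{braid} the choice does not matter. By base change, $\Xi_i$ is push-forward to $[\fp_i\times X/\fP_i]$ followed by pull-back.

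We record some properties of these functors. Restricting to the two components gives exact triangles
\begin{equation}\label{tri}
\TT_i^-E\to\Xi_iE\to E,\qquad E\to\Xi_iE\to\TT_i^+E,
\end{equation}
where $E\to\Xi_iE$ is given by the function equal to $\alpha_i$ on $C_i^0$ and to $0$ on $C_i^1$. Restricting to $D_i$ gives an exact triangle
\begin{equation}\label{wall}
\TT_i^{(m-1)}E\to\TT_i^{(m)}E\to\operatorname{Cone}\big(\alpha_i:\theta_{m\alpha_i}E\to\theta_{m\alpha_i}E\big).
\end{equation}
The line bundle on $\fP_i/\fB$ induced from $\lambda$ has degree $\langle\lambda,\alpha_i^\vee\rangle$, and has weight $s_i\lambda$ at the point $s_i$. Hence
\begin{equation}\label{bern}
\TT_i^{(m)}\theta_\lambda\cong\theta_{s_i\lambda}\TT_i^{(m+\langle\lambda,\alpha_i^\vee\rangle)}.
\end{equation}
By the adjunction formula, the relative dualizing sheaves of $C_i$ and $C_i^1$ over $\fb$ are $\cO$ and $\cO(-D_i)$. Hence
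\begin{equation}\label{dual}
\DD\Xi_i\cong\Xi_i\DD,\qquad\DD\TT_i^\pm\cong\TT_i^\mp\DD.
\end{equation}
Finally, when $X$ is a point, the blow-up gives $\TT_i^+\cO=\cO$ and $\TT_i^-\cO=\alpha_i\cO$. So
\begin{equation}\label{triv}
\TT_w^\pm\cO\cong\cO.
\end{equation}

We now specialize to $\gamma$. For $g\in G$ we have $g^{-1}\gamma\in\fn$, so there is a $T$-invariant map
$$\iota:G/B\times X\to[\fb\times X/\fB],\qquad(gB,x)\mapsto(g^{-1}\gamma,g^{-1}x).$$
We define a functor to $T$-equivariant coherent complexes on $X$ by
$$\Phi E=\operatorname{pr}_{X*}\big(\cO(-\rho)\otimes\iota^*E\big).$$
Let $\be\in\mathsf{D}(\Fl_J)$ be the structure sheaf of $\fb\times\{\text{base point}\}$.

\begin{prop}\label{basic}
Let $\mathbb{U}$ be a composition of functors $\Xi_i$ and $\TT_i^\pm$.
\begin{enumerate}
\item The support of $\Phi\mathbb{U}\be$ lies in $\Fl_{J,\gamma}$, and $\dim\Fl_{J,\gamma}\leq N$.
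\item For $i\neq0$ we have $\Phi\Xi_i=0$ and $\Phi\TT_i^-\cong\Phi[-1]$.
\item We have $\DD\Phi[-N]\cong\Phi\DD$.
\item For $\nu$ $J$-dominant, the push-forward of $\mathbb{U}\be\otimes\cL_\nu$ to $\fb$ is $\mathbb{U}\theta_\nu\cO$, and $R\Gamma(\Phi\mathbb{U}\be\otimes\cL_\nu)\cong\Phi\mathbb{U}\theta_\nu\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The condition that $\xi$ lies in the parahoric subalgebra $x$ holds on the support of $\be$, and it is invariant under $(\xi,x)\mapsto(g^{-1}\xi,g^{-1}x)$. So it holds on the support of $\mathbb{U}\be$, which gives the first claim. For the dimension we argue as in \cite[\S5]{KL}. Decompose $\Fl_J$ into orbits of the loop group of the maximal unipotent subgroup. An orbit has one coordinate $z_\alpha$ for each root $\alpha$ of $B$, with values in the $\alpha$-weight space modulo a lattice. The equations of $\Fl_{J,\gamma}$ prescribe $[\gamma,z_\alpha]$ in terms of the coordinates of smaller height. As $\gamma$ acts by a uniformizer, each equation has an affine line of solutions.

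(2) The complex $\iota^*\Xi_iE$ is pulled back from $G/P_i\times X$, where $P_i\supset B$ is the minimal parabolic. The bundle $\cO(-\rho)$ has degree $-1$ on the fibers of $G/B\to G/P_i$, so $\Phi\Xi_i=0$. Now use \eqref{tri}.

(3) This is Serre duality on $G/B$, whose canonical bundle is $\cO(-2\rho)$.

(4) This follows from base change and the projection formula, since $\cL_\nu$ is equivariant under all the $\fP_i$ and under $G$.
\end{proof}

\begin{definition}
For $w\in{}^fW^J$ let $\cM_w^\pm=\Phi\TT_w^\pm\be$. The maps $\TT_i^-\to\Xi_i\to\TT_i^+$ induce a map $c_w:\cM_w^-\to\cM_w^+$. We define $\cS_w$ to be the image of $\mathcal{H}^0(c_w)$.
\end{definition}

\begin{rmk}
Let $G=SL_2$, $J=\emptyset$ and $w=s_0$. Then $\Fl_\gamma$ is an infinite chain of projective lines. The complexes $\cM_w^-$ and $\cM_w^+$ are line bundles on three consecutive lines, of degrees $(-1,1,-1)$ and $(0,-1,0)$. The map $c_w$ vanishes on the middle line, and $\cS_w$ is $\cO(-1)$ on each outer line. If $\cL_\lambda$ has degrees $(m,p-m,m)$, then $\cM_w^\pm\otimes\cL_\lambda$ has $p+m$ independent sections and $\cS_w\otimes\cL_\lambda$ has $2m$. These are the dimensions of $\nabla(p+m-1)$ and $L(p+m-1)$.
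\end{rmk}

\section{Sections of the sheaves}

\subsection{Recognizing Cohen--Macaulay sheaves}
Our arguments only bound complexes from above. The following standard lemma turns two such bounds into exactness.

\begin{lem}\label{cm}
Let $Y$ be a smooth variety and $Z$ a projective scheme over a field. Let $E$ be a bounded coherent complex on $Y\times Z$ whose support has dimension at most $\dim Y+d$, and let $\DD$ be duality relative to $Y$. If $E$ and $\DD E[-d]$ lie in $D^{\leq0}$, then $E$ is a sheaf. It is zero or Cohen--Macaulay of pure dimension $\dim Y+d$.
\end{lem}
\begin{proof}
We may assume $Z=\mathbb{P}^c$. Then $\DD[-d]$ is locally $R\mathcal{H}om(-,\cO)[c-d]$. On complexes supported in codimension at least $c-d$, it sends $D^{\leq0}$ to $D^{\geq0}$. Applying this to $E$ and to its dual shows that both are sheaves. So $\mathcal{E}xt^j(E,\cO)=0$ for $j\neq c-d$, as required.
\end{proof}

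\subsection{Sections and simple modules}
Let $\operatorname{CM}(\Fl_{J,\gamma})$ be the category of $T$-equivariant coherent sheaves on $\Fl_J$ that are set-theoretically supported on $\Fl_{J,\gamma}$, and are zero or Cohen--Macaulay of pure dimension $N$.

\begin{thm}\label{main}
Let $p\geq5$, and let $\lambda$ be dominant of level $p$ with stabilizer $W_J$. There is an exact faithful functor
$$\cF:\Rep_\lambda\to\operatorname{CM}(\Fl_{J,\gamma})$$
with the following properties.
\begin{enumerate}
\item It sends $\Delta(\mu_w)$, $\nabla(\mu_w)$ and $L(\mu_w)$ to $\cM_w^-$, $\cM_w^+$ and $\cS_w$.
\item If $[V]=\sum_ya_y[\Delta(\mu_y)]$ and $\nu$ is $J$-dominant of any level, then
$$H^{>0}(\cF(V)\otimes\cL_\nu)=0,\qquad\ch H^0(\cF(V)\otimes\cL_\nu)=\sum_ya_y\,\chi(\overline{y\nu}-\rho).$$
\item There are isomorphisms of $T$-modules $H^0(\cF(V)\otimes\cL_\lambda)\cong V$, natural in $V$. In particular $H^0(\cS_w\otimes\cL_\lambda)\cong L(\mu_w)$.
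\end{enumerate}
\end{thm}
\begin{proof}
We use one result from each appendix. Proposition \ref{functor} gives a triangulated functor $\cF$ from $D^b(\Rep_\lambda)$ to $T$-equivariant coherent complexes on $\Fl_J$. It sends a non-zero map $\Delta(\mu_w)\to\nabla(\mu_w)$ to $c_w$. Lemma \ref{bounds} shows that $\cM_y^-$ and $R\Gamma(\cM_y^-\otimes\cL_\nu)$ lie in $D^{\leq0}$.

Let $V$ be a module. Every simple module is a quotient of a Weyl module, by a submodule with smaller highest weights. So, by induction, $V$ is an iterated extension of objects $\Delta(\mu_y)[m]$ with $m\geq0$. It follows that $\cF(V)$ is supported on $\Fl_{J,\gamma}$, and that $\cF(V)$ and $R\Gamma(\cF(V)\otimes\cL_\nu)$ lie in $D^{\leq0}$.

Dually, $V$ is an iterated extension of objects $\nabla(\mu_y)[-m]$ with $m\geq0$. By \eqref{dual} and Proposition \ref{basic}(3) we have $\DD\cM_y^+[-N]\cong\cM_y^-$. So $\DD\cF(V)[-N]$ lies in $D^{\leq0}$, and Lemma \ref{cm} shows that $\cF(V)\in\operatorname{CM}(\Fl_{J,\gamma})$. A triangulated functor that sends modules to sheaves is exact on modules, and therefore preserves images. This proves (1) and the vanishing in (2).

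By additivity, it is enough to compute the Euler characteristic in (2) for $V=\Delta(\mu_y)$. By \eqref{wall}, the action of $\TT_i^{(m)}$ on the Grothendieck group does not depend on $m$. By \eqref{bern} and \eqref{triv} it sends $[\theta_\nu\cO]$ to $[\theta_{s_i\nu}\cO]$. So by Proposition \ref{basic}(4), $R\Gamma(\cM_y^-\otimes\cL_\nu)$ has the same class as
$$\Phi\theta_{y\nu}\cO=R\Gamma\big(G/B,\cO(\overline{y\nu}-\rho)\big).$$
This proves (2).

Taking $\nu=\lambda$ shows that the two sides of (3) have the same character. In particular $\cF$ kills no non-zero module, so it is faithful. Now fix a weight, and consider the corresponding weight spaces of the two sides of (3). These are exact functors of $V$, so their duals are represented by injective rational $G$-modules. The two functors have the same dimension on each simple module. So the two injectives have isomorphic socles, and are isomorphic. This proves (3).
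\end{proof}

\begin{rmk}
The group $G$ does not preserve $\Fl_{J,\gamma}$, so only the action of $T$ in (3) is geometric. We do not claim that the isomorphism in (3) is canonical, or that $\cF$ is full. Note also that $c_w$ is given by the same formulas in all characteristics. For fixed $J$ and $w$, the prime affects the coefficients of $[L(\mu_w)]$ only through taking the image of $c_w$.
\end{rmk}

\subsection{Degrees and fixed points}
For an $N$-dimensional component $Y$ of $\Fl_{J,\gamma}$, let $m_{w,Y}\geq0$ be the length of $\cS_w$ at its generic point.

\begin{cor}\label{degree}
In the setting of Theorem \ref{main}, for every $J$-dominant $\nu$,
\begin{equation}\label{deg}
\dim H^0(\cS_w\otimes\cL_\nu)=\frac1{N!}\sum_Ym_{w,Y}\,(\cL_\nu^N\cdot Y).
\end{equation}
Hence, as $\lambda$ runs over the dominant weights of level $p$ with stabilizer $W_J$, the dimension of $L(\overline{w\lambda}-\rho)$ is given by a homogeneous polynomial of degree $N$ in the numbers $\langle\lambda,\alpha_i^\vee\rangle$, with non-negative coefficients.
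\end{cor}
\begin{proof}
By Theorem \ref{main}(2) and Weyl's dimension formula, the left side is a homogeneous polynomial of degree $N$ in $\nu$. So it equals its leading term, which is the right side by asymptotic Riemann--Roch. The coefficients are non-negative because the bundles attached to the fundamental weights are nef. Finally, $\cS_w$ does not depend on $\lambda$.
\end{proof}

We now return to the setting of \cite{BA}. We write $P_{x,y}$ for the Kazhdan--Lusztig polynomials of $W$.

\begin{cor}\label{complex}
Let $k=\mathbb{C}$, $J=\emptyset$ and $w\in{}^fW$. Then $\cS_w\in\operatorname{CM}(\Fl_\gamma)$. For $\nu$ dominant, $\cS_w\otimes\cL_\nu$ has no higher cohomology, \eqref{deg} holds, and
\begin{equation}\label{lcf}
\ch H^0(\cS_w\otimes\cL_\nu)=\sum_{y\in{}^fW}(-1)^{\ell(w)-\ell(y)}P_{w_0y,w_0w}(1)\,\chi(\overline{y\nu}-\rho).
\end{equation}
The $T$-fixed points in the support of $\cS_w$ are exactly the $x\leq w_0w$.
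\end{cor}
\begin{proof}
The map $c_w$ is defined over a finitely generated subring of $\mathbb{C}$, compatibly with base change. After localizing this ring, $\gamma$ keeps its form at every point. By generic flatness we may also assume that the cohomology sheaves of $\cM_w^\pm$ and the cokernel of $\mathcal{H}^0(c_w)$ are flat. Then $\cS_w$ is flat and commutes with base change.

Choose a closed point whose characteristic is so large that Lusztig's character formula holds for the regular weights $\mu_w$ (see \cite{AJS} and \cite[II.8.22]{J}). At this point the first claims hold by Theorem \ref{main}. Cohen--Macaulayness, vanishing of cohomology and the equivariant Euler characteristic pass to the generic fiber of a flat projective family. Then \eqref{deg} follows as before.

By construction the support lies in the Schubert variety of $w_0w$. By localization in equivariant $K$-theory \cite{T}, the left side of \eqref{lcf} is $\sum_xf_xe^{\overline{x\nu}}$. Here $x$ runs over the fixed points in the support, and the $f_x$ are rational functions on $T$ independent of $\nu$. The maps $\nu\mapsto e^{\overline{x\nu}}$ are distinct characters of the monoid of dominant weights, so they are linearly independent. Expanding \eqref{lcf} by Weyl's formula, the coefficient of $e^{\overline{x\nu}}$ is $\pm P_{x,w_0w}(1)$ divided by the Weyl denominator. This is non-zero for every $x\leq w_0w$.
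\end{proof}

\begin{rmk}
Suppose that $\nu$ is strictly dominant, and that its level $l$ is odd, larger than the Coxeter number, and prime to $3$ in type $G_2$. Then \eqref{lcf} is the character of the simple module of highest weight $\overline{w\nu}-\rho$ of Lusztig's quantum group at a primitive $l$th root of unity \cite{ABG}. So one sheaf on the complex affine Springer fiber gives these characters for all such $l$.
\end{rmk}

\begin{rmk}
Let $X_w\subset\Fl$ be the Schubert cell. By induction on a reduced word, both sheaves $\mathcal{H}^0(\TT_w^\pm\be)$ restrict on $\fb\times X_w$ to the structure sheaf of the zero scheme of the vector field $\xi$. For $w\in{}^fW$ we have $GX_w\cong G\times^BX_w$, and this orbit misses the boundary of $X_w$. So over $GX_w$ the sheaf $\cS_w$ is a line bundle on the zero scheme of $\gamma$. Suppose that $k=\mathbb{C}$, that $G$ is simply laced and that $w$ lies in the fundamental box. Then this scheme is smooth and its closure is the component $Y_w$ \cite[\S2]{BA}. Thus $m_{w,Y_w}=1$, and $(\cL_\nu^N\cdot Y_w)$ is at most $N!$ times the dimension given by \eqref{lcf}. For $\cL_\nu$ ample, equality holds exactly when the support of $\cS_w$ is $Y_w$.
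\end{rmk}

\appendix
\section{Vanishing lemmas}

\begin{lem}\label{braid}
The functors $\TT_i^+$ and $\TT_i^-$ are mutually inverse, and the $\TT_i^+$ satisfy the braid relations, up to isomorphism.
\end{lem}
\begin{proof}
Let $K$ be a set of one or two indices with $W_K$ finite, and let $L$ be the adjoint semisimple quotient of $\fP_K$. Let $\tilde\fl\to\fl$ be its Grothendieck resolution. As $6$ is invertible, $\fl\cong\fl^*$. The map $[\fb\times X/\fB]\to[\fp_K\times X/\fP_K]$ is a flat base change of $[\tilde\fl/L]\to[\fl/L]$. So equivariant coherent complexes on $\tilde\fl\times_\fl\tilde\fl$ act on $\mathsf{D}(X)$ by convolution.

For $i\in K$, the kernels of $\TT_i^+$ and $\TT_i^-$ are the sheaves denoted $\cO_{Z_s}$ and $\cO_{Z_s}(-\rho,\rho-\alpha)$ in \cite{BR}. By \cite[Theorem 1.3.2 and \S1.5]{BR}, over $\ZZ[1/6]$ these are mutually inverse and satisfy the braid relations, as equivariant kernels on $\tilde\fl\times\tilde\fl$. Each relation can be written as saying that a certain convolution is the structure sheaf of the diagonal. Push-forward along a closed embedding is exact and fully faithful on sheaves, so the same relations hold on $\tilde\fl\times_\fl\tilde\fl$.
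\end{proof}

We now let the twists vary with a real parameter. For a word $\bi=(i_1,\dots,i_d)$ with product $w$, put $\beta_l=s_{i_d}\cdots s_{i_{l+1}}\alpha_{i_l}$. For $\nu\in\XX\otimes\mathbb{R}$ define
$$\TT_\bi^\nu=\TT_{i_1}^{(m_1)}\cdots\TT_{i_d}^{(m_d)},\qquad m_l=\lfloor\langle\nu,\beta_l^\vee\rangle\rfloor.$$
For a concatenation we have $\TT_{\bi'\bi}^\nu=\TT_{\bi'}^{w\nu}\TT_\bi^\nu$. For $\mu\in\XX$, formula \eqref{bern} gives
\begin{equation}\label{shift}
\TT_\bi^\nu\theta_\mu\cong\theta_{w\mu}\TT_\bi^{\nu+\mu}.
\end{equation}
We call $\nu$ \emph{generic} if $\langle\nu,\beta^\vee\rangle\notin\ZZ$ for all real roots $\beta$.

\begin{lem}\label{indep}
If $\nu$ is generic, then up to isomorphism $\TT_\bi^\nu$ depends only on $\nu$ and $w$, whether or not $\bi$ is reduced. We denote it by $\TT_w^\nu$.
\end{lem}
\begin{proof}
We only need to check the Coxeter relations. So we may assume that the letters of $\bi$ generate a finite group $W'$. By \eqref{shift} we may translate $\nu$ by the root lattice of $W'$, and so arrange that $|\langle\nu,\beta^\vee\rangle|<1$ for all roots $\beta$ of $W'$. Write $\nu=x\nu_0$, with $x\in W'$ and $\nu_0$ dominant for $W'$. For $y,s_i\in W'$, the functor $\TT_{(i)}^{y\nu_0}$ is $\TT_i^+$ if $s_iy>y$, and $\TT_i^-$ otherwise. By Lemma \ref{braid} it is $\TT_{s_iy}^+(\TT_y^+)^{-1}$ in both cases. So the product telescopes to $\TT_{wx}^+(\TT_x^+)^{-1}$.
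\end{proof}

\begin{lem}\label{vanish}
Let $X$ be a point. For every $w\in W$ and every dominant $\lambda\in\XX$, the complex $\TT_w^-\theta_\lambda\cO$ lies in $D^{\leq0}$.
\end{lem}
\begin{proof}
We first prove the following claim, by induction on $\ell(w)$. If $\nu$ is generic, and the numbers $\langle\nu,\alpha_i^\vee\rangle$ are positive and linearly independent over $\mathbb{Q}$, then $\TT_w^\nu\cO\in D^{\leq0}$.

Take a reduced word $\bi$ for $w$, and put $M(u)=\TT_\bi^{u\nu}\cO$ for $0<u\leq1$. The $\beta_l$ are distinct positive roots, so the exponents $m_l$ increase with $u$ and jump finitely many times. For small $u$ they are all zero, and $M(u)\cong\cO$ by \eqref{triv}.

Suppose that a jump occurs at $u$, say $\langle u\nu,\beta_l^\vee\rangle=m\in\ZZ$. By linear independence, $\pm\beta_l^\vee$ are the only real coroots with an integer value on $u\nu$. So only the $l$th exponent changes, from $m-1$ to $m$. Let $\bi'$ be $\bi$ with its $l$th letter removed. Then \eqref{wall} gives an exact triangle
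$$M(u-\epsilon)\to M(u)\to\operatorname{Cone}(M'\to M'),$$
where $M'$ is a twist of $\TT_{\bi'}^{u\nu}\cO$ by a character. Indeed, $\kappa=s_{i_{l+1}}\cdots s_{i_d}u\nu$ satisfies $s_{i_l}\kappa+m\alpha_{i_l}=\kappa$. So moving $\theta_{m\alpha_{i_l}}$ to the left by \eqref{shift} changes the parameter of the first $l-1$ factors from $s_{i_l}\kappa$ to $\kappa$.

The roots attached to $\bi'$ are the $s_{\beta_l}\beta_j$ for $j<l$ and the $\beta_j$ for $j>l$. None of them is $\pm\beta_l$. So $\TT_{\bi'}^{u\nu}=\TT_{\bi'}^{u'\nu}$ for all $u'$ near $u$, and we can choose $u'\nu$ generic. The product of $\bi'$ is shorter than $w$, so $M'\in D^{\leq0}$ by Lemma \ref{indep} and induction. Hence the property $M(u)\in D^{\leq0}$ survives each jump, which proves the claim.

Now let $\lambda$ be dominant. If it has level $0$, it is fixed by $W$, and the lemma follows from \eqref{bern} and \eqref{triv}. Otherwise its stabilizer is a finite standard parabolic subgroup, with longest element $z$. Choose $\eta$ such that the numbers $\langle\eta,\alpha_i^\vee\rangle$ are small and positive and, together with $1$, linearly independent over $\mathbb{Q}$. Then $\nu=\lambda-z\eta$ satisfies the hypotheses of the claim. We also have $z\nu=\lambda-\eta$, $\TT_z^\nu=\TT_z^+$ and $\TT_w^{-\eta}=\TT_w^-$. Therefore
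$$\TT_w^-\theta_\lambda\cO\cong\theta_{w\lambda}\TT_w^{z\nu}\cO\cong\theta_{w\lambda}\TT_w^{z\nu}\TT_z^\nu\cO\cong\theta_{w\lambda}\TT_{wz}^\nu\cO,$$
which lies in $D^{\leq0}$ by the claim.
\end{proof}

The push-forward in the definition of $\Phi$ could create cohomology in degrees up to $N$. We rule this out by a shift of degrees, as in Demazure's proof of Bott's theorem \cite{D}.

\begin{lem}\label{bounds}
For every word $\bi$ we have $\Xi_\bi\be\in D^{\leq0}$. Let $\mathbb{U}$ be either $\Xi_\bi$, or $\TT_w^-$ with $w\in{}^fW$. Then $\Phi\mathbb{U}\be$ and $R\Gamma(\Phi\mathbb{U}\be\otimes\cL_\nu)$ lie in $D^{\leq0}$, for every $J$-dominant $\nu$. Moreover $\Phi\Xi_\bi\be$ is a sheaf.
\end{lem}
\begin{proof}
The object $\TT_x^-\Xi_iE$ is an extension of $\TT_x^-E$ and $\TT_{xs_i}^-E$, in some order. To see this, apply $\TT_x^-$ to the first triangle in \eqref{tri} if $xs_i>x$, and to the second one otherwise. By induction, $\TT_x^-\Xi_\bi E$ is an iterated extension of objects $\TT_y^-E$. So Lemma \ref{vanish} gives $\TT_x^-\Xi_\bi\theta_\nu\cO\in D^{\leq0}$ for all $x$. Take $x=1$ and $\cL_\nu$ sufficiently ample. Then Proposition \ref{basic}(4) and Serre's theorems give $\Xi_\bi\be\in D^{\leq0}$.

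For $w\in{}^fW$ we have $\TT_{w_0}^-\TT_w^-=\TT_{w_0w}^-$. So for both choices of $\mathbb{U}$, the complex $\TT_{w_0}^-\mathbb{U}\theta_\nu\cO$ lies in $D^{\leq0}$. As $\dim G/B=N$, its image under $\Phi$ lies in $D^{\leq N}$. As $\ell(w_0)=N$, parts (2) and (4) of Proposition \ref{basic} give
$$R\Gamma(\Phi\mathbb{U}\be\otimes\cL_\nu)\cong\Phi\mathbb{U}\theta_\nu\cO\cong\Phi\TT_{w_0}^-\mathbb{U}\theta_\nu\cO\,[N]\in D^{\leq0}.$$
Taking $\cL_\nu$ sufficiently ample shows that $\Phi\mathbb{U}\be\in D^{\leq0}$. Finally, $\Phi\Xi_\bi\be$ is fixed by $\DD[-N]$, so it is a sheaf by Lemma \ref{cm}.
\end{proof}

\section{Tilting modules and Bott--Samelson sheaves}

The aim of this appendix is the following result. We keep the notation of Theorem \ref{main}, and put $X=\Fl_J$.

\begin{prop}\label{functor}
There is a $k$-linear triangulated functor $\cF$ from $D^b(\Rep_\lambda)$ to the bounded derived category of $T$-equivariant coherent sheaves on $X$, which for each $w\in{}^fW^J$ sends a non-zero map $\Delta(\mu_w)\to\nabla(\mu_w)$ to $c_w:\cM_w^-\to\cM_w^+$.
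\end{prop}

\subsection{Flatness of Bott--Samelson sheaves}
Distinct positive affine roots can become proportional modulo $p$. For this reason we work over the ring $\OO$ of Witt vectors of $k$. The objects $\fb$, $\fB$, $X$ and $C_i$ are defined and flat over $\OO$ \cite{PR}, so the functors $\Xi_i$ and $\TT_i^\pm$ are defined over $\OO$ and commute with base change. Let $A=\OO[\alpha_0,\dots,\alpha_n]$ be the ring of functions on $\fh$, let $Q$ be its fraction field, and let $\mathfrak{m}=(p,\alpha_0,\dots,\alpha_n)$. A prime of $A$ of height one contains at most one positive real root. Put $\cE_\bi=\Xi_\bi\be$, computed over $\OO$.

\begin{lem}\label{flat}
The complex $\cE_\bi$ is a sheaf, and it is flat over $A$.
\end{lem}
\begin{proof}
It is enough to show that the derived restriction to $(h+\fn)\times X$ is a sheaf, for every geometric point $h$ of $\fh$. This restriction lies in $D^{\leq0}$ by Lemma \ref{bounds}, and it is self-dual by \eqref{dual}. It is supported on pairs $(\xi,x)$ such that the vector field $\xi$ vanishes at $x$. If $x$ lies in a Schubert cell of dimension $d$, this imposes $d$ independent affine linear conditions on $\xi$, since $\fn$ spans the tangent space of the cell. So the support has at most the dimension of $\fn$, and Lemma \ref{cm} applies.
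\end{proof}

\subsection{Morphisms of Bott--Samelson sheaves}
Define left $A$-modules by $B_\emptyset=A$ and $B_{i\bi}=A\otimes_{A^{s_i}}B_\bi$. After inverting $\alpha_i$, the map
\begin{equation}\label{split}
f\otimes m\mapsto(fm,\ s_i(f)m)
\end{equation}
identifies $B_{i\bi}$ with the sum of $B_\bi$ and its twist by $s_i$. So $Q\otimes_AB_\bi$ is a sum of lines indexed by the subwords of $\bi$. Grouping the subwords by their product, we get $Q\otimes_AB_\bi=\bigoplus_{y\in W/W_J}B_\bi^y$. We call an $A$-linear map $B_\bi\to B_{\bi'}$ \emph{admissible} if it respects these decompositions.

For $f\in A$, the function $b^*f$ equals $a^*f$ on $C_i^0$ and $a^*(s_if)$ on $C_i^1$. So we can define an $A$-linear map $j$ from $B_\bi$ to the invariant sections of $\cE_\bi$ inductively, by $j(1)=1$ and $j(f\otimes m)=a^*f\cdot b^*j(m)$. The next lemma is proved by localizing at primes of height one, in the manner of \cite{AJS}.

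\begin{lem}\label{lift}
For every admissible map $\phi:B_\bi\to B_{\bi'}$ there is a unique morphism of equivariant sheaves $\cE(\phi):\cE_\bi\to\cE_{\bi'}$ such that $\cE(\phi)\circ j=j\circ\phi$.
\end{lem}
\begin{proof}
For $y\in W/W_J$ let $X_y$ be the Schubert cell. Let $U_y\subset\fh$ be the open set where all the roots $\beta>0$ with $s_\beta y<y$ are invertible. Order the root coordinates on $X_y$ by height. Then the equations for a zero of $\xi$ on $X_y$ are triangular, with these roots on the diagonal up to sign. So for $\xi$ over $U_y$ there is a unique zero $x_y(\xi)$, which is a regular function of $\xi$. Let $Z_y\subset\fb\times X$ be the closure of the graph of $x_y$.

Where $\alpha_i$ is invertible, $C_i^0$ and $C_i^1$ are disjoint, and $C_i^1$ is the graph of an involution $\tau_i$ of $[\fb\times X/\fB]$ lying over $s_i$. A generic $\xi$ is conjugate under $\fB$ to its image $h\in\fh$. Since $x_y(h)=y$ and $\tau_i(h,y)=(s_ih,s_iy)$, we have $\tau_iZ_y=Z_{s_iy}$.

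Let $\fq\subset A$ be a prime of height at most one. We claim that $(\cE_\bi)_\fq$ is a direct sum of cyclic sheaves $\cO\cdot j(m_l)$ with $m_l\in(B_\bi)_\fq$, each of which is the localization of
\begin{enumerate}
\item[(I)] $\cO_{Z_y}$, where $\fq\in U_y$; or
\item[(II)] $\cO_{Z_y\cup Z_{s_\beta y}}$, where $\fq=(\beta)$ for a real root $\beta$, and $s_\beta y\neq y$.
\end{enumerate}
For $\fq=0$ we claim in addition that the $m_l$ form a basis, and that $m_l\in B_\bi^y$ when the summand is $\cO_{Z_y}$. This is clear for the empty word. We pass from $\bi$ to $i\bi$.

Suppose that $\alpha_i\notin\fq$. Then $(\cE_{i\bi})_\fq=(\cE_\bi)_\fq\oplus\tau_i^*(\cE_\bi)_{s_i\fq}$, and $j$ matches this decomposition with \eqref{split}. The sets $U_{s_iy}$ and $s_iU_y$ agree where $\alpha_i$ is invertible, so $\tau_i^*$ preserves the two types. The claim follows in this case.

Suppose that $\fq=(\alpha_i)$. As $\fq$ is stable under $s_i$, localization at $\fq$ commutes with $\Xi_i$. So we can treat each summand $E=\cO\cdot j(m)$ separately. If $E$ has type (I), then $b^*E$ is the structure sheaf of the graph of the map
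$$\psi:C_i\to X,\qquad(\xi,g\fB)\mapsto g\,x_y(g^{-1}\xi),$$
and $\fq\in U_y$ forces $s_iy\geq y$. There are three cases.
\begin{itemize}
\item Type (I) with $s_iy>y$. The map $\fP_i\times^\fB X_y\to X$ is an immersion. So $a$ is a proper monomorphism on the graph of $\psi$, hence a closed embedding. Its image is the reduced scheme $Z_y\cup Z_{s_iy}$. Thus $\Xi_iE$ has type (II), with generator $j(1\otimes m)$.
\item Type (I) with $s_iy=y$. The maps $\psi$ and $x_y\circ a$ agree at the generic points of both components of the reduced scheme $C_i$, so they are equal. Thus $b^*E=a^*E$.
\item Type (II). By the first case, $E$ and its generator are pulled back from $[\fp_i\times X/\fP_i]$. Thus again $b^*E=a^*E$.
\end{itemize}
In the last two cases $\Xi_iE=E\otimes a_*\cO_{C_i}$. The complex $a_*\cO_{C_i}$ is the sheaf of pairs of functions on $\fb$ that are congruent modulo $\alpha_i$. It is free with basis $1$ and $b^*\alpha_i$, as $2$ is invertible. So $\Xi_iE\cong E\oplus E$, with generators $j(1\otimes m)$ and $j(1\otimes\alpha_im)$. This proves the claim.

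For $\fq=0$, the claim says that $j$ identifies $Q\otimes_A\cE_\bi$ with $\bigoplus_yB_\bi^y\otimes_A\cO_{Z_y}$. So $\cE(\phi)$ exists over $Q$, and there it is unique and equivariant. For $\fq$ of height one, the sheaf $(\cE_\bi)_\fq$ is generated by $j(B_\bi)$, so it is sent into $(\cE_{\bi'})_\fq$. A flat $A$-module is the intersection of its localizations at the primes of height one. So the lemma follows from Lemma \ref{flat}.
\end{proof}

By uniqueness, $\phi\mapsto\cE(\phi)$ is $A$-linear and compatible with composition, and $\cE(1\otimes\phi)=\Xi_i\cE(\phi)$.

\subsection{The functor on tilting modules}
Let $\check G$ be the Langlands dual group, over an algebraically closed field of positive characteristic different from $p$. Let $\check X_J$ be the neutral component of its partial affine flag variety of type $J$. Its affine Weyl group is $W$, and its affine Cartan matrix is the transpose of ours. Sending its $i$th simple root to $2\alpha_i/(\alpha_i,\alpha_i)$, where short roots have squared length $2$, identifies $H^\bullet_{\check T\times\mathbb{G}_m}(\mathrm{pt},\OO)$ with $A$, compatibly with $W$.

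Let $\cP_\bi$ be the direct image to $\check X_J$ of the constant sheaf on the Bott--Samelson variety of $\bi$. Let $\mathsf{BS}$ be the category with objects the $\cP_\bi$ and with morphisms
$$\Hom^\bullet(\cP_\bi,\cP_{\bi'})=\bigoplus_m\Hom(\cP_\bi,\cP_{\bi'}[m]).$$
These are taken equivariantly for the Iwahori subgroup and loop rotation, with coefficients extended from $\ZZ_p$ to $\OO$. Let $\mathsf{P}$ be the category of Iwahori--Whittaker parity complexes on $\check X_J$ with coefficients in $k$, again with morphisms $\Hom^\bullet$. We use two results of Riche and Williamson.

\begin{enumerate}
\item[(a)] \cite[Theorems 1.2, 1.4 and 1.6]{RW2}. The category of tilting modules in $\Rep_\lambda$ is equivalent to $\mathsf{P}$. The orbits that carry a Whittaker local system are indexed by ${}^fW^J$, and $T(\mu_w)$ corresponds to the indecomposable object whose support is the closure of the orbit $w$. This orbit lies in the Iwahori orbit of $\mu_w+\rho$ in the affine Grassmannian. So if the orbit $y$ lies in its closure, then $\mu_y\leq\mu_w$ in the dominance order.
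\item[(b)] \cite[\S\S11.5, 11.7]{RW1}. Whittaker averaging $\operatorname{Av}:\mathsf{BS}\to\mathsf{P}$ is full. Its kernel is generated by $\mathfrak{m}$ and the identity maps of the $\cP_\bi$ with $i_1\neq0$. Every indecomposable object of $\mathsf{P}$ is a summand of some $\operatorname{Av}\cP_\bi$.
\end{enumerate}

Statement (b) is given there for $J=\emptyset$. The general case follows by adjunction for $\pi:\check X_\emptyset\to\check X_J$. Indeed, $\Hom^\bullet(\pi_*\cP,\pi_*\cP')=\Hom^\bullet(\cP,\pi^!\pi_*\cP')$, the complex $\pi^!\pi_*\cP'$ is parity, and averaging commutes with $\pi_*$ and $\pi^!$.

The equivariant cohomology of $\cP_\bi$ is $B_\bi$, as $2$ is invertible. By the localization theorem, $B_\bi^y$ is the contribution of the stalk at the fixed point $y$. So morphisms in $\mathsf{BS}$ induce admissible maps. By Lemma \ref{lift} we obtain an $\OO$-linear functor
$$\cP_\bi\mapsto\Phi(k\otimes_\OO\cE_\bi)=\Phi\Xi_\bi\be.$$
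Its values are sheaves by Lemma \ref{bounds}. It kills $\mathfrak{m}$, because $\iota$ takes values in $\fn$. It kills the $\cP_\bi$ with $i_1\neq0$, by Proposition \ref{basic}(2). So by (a) and (b) it induces an additive functor $\cF$ from tilting modules to equivariant coherent sheaves. The category $D^b(\Rep_\lambda)$ is the bounded homotopy category of tilting modules, and we extend $\cF$ to it term by term.

\subsection{Computing the functor on Weyl modules}
Consider the maps
$$B_{i\bi}\to B_\bi,\quad f\otimes m\mapsto fm,\qquad\qquad B_\bi\to B_{i\bi},\quad m\mapsto\tfrac12(\alpha_i\otimes m+1\otimes\alpha_im).$$
Up to units they come from the restriction and Gysin maps in $\mathsf{BS}$. By the uniqueness in Lemma \ref{lift}, $\cE$ sends them to the maps $\Xi_i\cE_\bi\to\cE_\bi$ and $\cE_\bi\to\Xi_i\cE_\bi$ of \eqref{tri}.

Fix a reduced word for $w\in{}^fW^J$. Let $F_w^-$ be the convolution along this word of the complexes $[\cP_i\to\cP_\emptyset]$, in degrees $0$ and $1$, pushed forward to $\check X_J$. Define $F_w^+$ in the same way from the complexes $[\cP_\emptyset\to\cP_i]$, in degrees $-1$ and $0$. These are the Rouquier complexes. They have the same term in degree $0$, and its identity is a chain map $c:F_w^-\to F_w^+$.

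If a derived functor sends every term of a bounded complex of sheaves to a sheaf, then it can be computed on that complex term by term. We apply this to the $\Xi_i$, one letter at a time, and use \eqref{tri}. It shows that $\cE(F_w^\pm)\cong\TT_w^\pm\be$. Applying it to $\Phi$ as well, we find that $\cF$ sends $\operatorname{Av}c$ to $c_w$. So Proposition \ref{functor} follows from the next lemma, which is a form of the known fact that Rouquier complexes are standard and costandard objects (see \cite{LW}).

\begin{lem}
In $D^b(\Rep_\lambda)$ we have $\operatorname{Av}F_w^-\cong\Delta(\mu_w)$ and $\operatorname{Av}F_w^+\cong\nabla(\mu_w)$, and $\operatorname{Av}c\neq0$.
\end{lem}
\begin{proof}
We first show that for $\cP\in\mathsf{P}$, the cohomology of the complex $\Hom^\bullet(\operatorname{Av}F_w^-,\cP)$ is naturally the total costalk of $\cP$ along the orbit $w$, placed in degree $0$. By adjunction we may assume $J=\emptyset$. The case $w=1$ is clear, as $\operatorname{Av}\cP_\emptyset$ is extended by zero from its orbit.

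Let $w=w's_i>w'$, so that $w'\in{}^fW$, and let $\pi_i$ be the projection to $\check X_{\{i\}}$. By adjunction and induction, we have to compute the kernel and cokernel of the map induced by $\cP\to\pi_i^!\pi_{i*}\cP$ on costalks at a point $x$ of the orbit $w'$. The target is the cohomology of the $!$-restriction of $\cP$ to the fiber of $\pi_i$ through $x$. This fiber is the union of $x$ and an affine line in the orbit $w$, on which the Whittaker local system is constant. By parity, the long exact sequence of this decomposition breaks into short exact sequences. So the map is injective, and its cokernel is the costalk along $w$, as required.

Let $\mathsf{D}_<$ be the triangulated subcategory generated by the $T(\mu_y)$ with $\mu_y<\mu_w$. By (a), the orbit $w$ is not in the support of any of these objects. So $\operatorname{Av}F_w^-$ is left orthogonal to $\mathsf{D}_<$. As $w$ is minimal in $W_fwW_J$, the terms of $\operatorname{Av}F_w^\pm$ coming from proper subwords are supported on the boundary of the orbit $w$. So they lie in $\mathsf{D}_<$. Similarly, the term in degree $0$ is the sum of $T(\mu_w)$ and an object of $\mathsf{D}_<$. Hence $\operatorname{Av}F_w^-$ maps to $T(\mu_w)$ with cone in $\mathsf{D}_<$.

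An object that is left orthogonal to $\mathsf{D}_<$ and has such a map is unique up to isomorphism. The Weyl module $\Delta(\mu_w)$ has both properties, so $\operatorname{Av}F_w^-\cong\Delta(\mu_w)$. The dual argument, with stalks in place of costalks, gives $\operatorname{Av}F_w^+\cong\nabla(\mu_w)$. Finally, $\operatorname{Av}c$ is an isomorphism modulo $\mathsf{D}_<$, and $T(\mu_w)$ is non-zero modulo $\mathsf{D}_<$. So $\operatorname{Av}c\neq0$.
\end{proof}

\begin{thebibliography}{BBAMY}
\bibitem[AJS]{AJS} H. H. Andersen, J. C. Jantzen, W. Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[ABG]{ABG} S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).
\bibitem[BBAMY]{BBAMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, \emph{Affine Springer fiber and the small quantum group}, arXiv:2604.11966.
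\bibitem[BBASV]{BBASV} R. Bezrukavnikov, P. Boixeda Alvarez, P. Shan, E. Vasserot, \emph{A geometric realization of the center of the small quantum group}, arXiv:2205.05951.
\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).
\bibitem[BR]{BR} R. Bezrukavnikov, S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[BA]{BA} P. Boixeda Alvarez, \emph{Fixed points and components of equivalued affine Springer fibers}, arXiv preprint (2019).
\bibitem[DV]{DV} D. Davis, K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.
\bibitem[D]{D} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. 33 (1976).
\bibitem[EGH]{EGH} M. Emerton, T. Gee, E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.
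\bibitem[FLH]{FLH} T. Feng, B. V. Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard Conjecture}, arXiv:2310.07006.
\bibitem[J]{J} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc. (2003).
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).
\bibitem[LW]{LW} N. Libedinsky, G. Williamson, \emph{Standard objects in 2-braid groups}, Proc. Lond. Math. Soc. 109 (2014).
\bibitem[PR]{PR} G. Pappas, M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).
\bibitem[RW1]{RW1} S. Riche, G. Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque 397 (2018).
\bibitem[RW2]{RW2} S. Riche, G. Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES 136 (2022).
\bibitem[T]{T} R. W. Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).
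\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \emph{Double affine Hecke algebras and affine flag manifolds, I}, in: Affine flag manifolds and principal bundles, Birkh\"auser (2010).
\end{thebibliography}

\end{document}
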